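\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[tm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\be}{\mathbf e}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ad}{Ad}
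\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title[Purity of affine Springer fibers]{Purity of affine Springer fibers in rank two and in types $A_3$ and $A_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goresky, Kottwitz and MacPherson conjectured that the homology of an affine Springer fiber is pure. We prove their conjecture for all complex reductive groups whose simple factors have type $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ or $G_2$. The result holds for every regular semisimple element, ramified or not, and for every parahoric subgroup. In particular, it settles the conjecture in semisimple rank two. The proof bounds the weights on the complement of the affine Springer fiber in the affine flag variety, by means of Slodowy slices in graded Lie algebras.
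\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and terminology}

\subsection{Introduction}

Let $G$ be a connected reductive group over $\C$, with Lie algebra $\fg$. Put $\cO=\C[\![t]\!]$ and $F=\C(\!(t)\!)$. To a regular semisimple element $\gamma\in\fg(F)$ and a parahoric subgroup $P\subset G(F)$, Kazhdan and Lusztig \cite{KL} attach the affine Springer fiber
\[
X^P_\gamma=\{gP\in G(F)/P\mid \Ad(g^{-1})\gamma\in\Lie P\}.
\]
It is a finite dimensional, locally finite union of projective varieties, so its homology carries a weight filtration. The \emph{purity conjecture} of Goresky, Kottwitz and MacPherson asserts that $H_i(X_\gamma^P,\Q)$ is pure of weight $-i$ for every $i$. It is stated in \cite[5.3]{GKM1} for the affine Grassmannian. The main results of that paper, for the affine Grassmannian and for the affine flag variety, are conditional on purity.

The conjecture holds if $\gamma$ is \emph{equivalued}, i.e., if all roots take values of the same valuation on $\gamma$ \cite{GKM2}. Beyond this case, progress has been made in type $A$, by constructing affine pavings inside the affine Grassmannian. Lucarelli \cite{Lu} treated the unramified elements for $\mathrm{PGL}_3$. Chen \cite{Ch1} completed the case of $\GL_3$ and treated the unramified elements for $\GL_4$. Piontkowski \cite{Pi} and Gorsky--Mazin--Oblomkov \cite{GMO} paved the compactified Jacobians of certain plane branches with two Puiseux pairs, which correspond to elliptic elements. As far as we know, the conjecture has remained open for each of the types $B_2$, $G_2$, $A_3$ and $A_4$.

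In this paper we prove it for these four types. We do not construct pavings. Instead, we use that the affine flag variety is pure. Restriction from it is therefore governed by the compactly supported cohomology of the \emph{complement} of the affine Springer fiber, one degree higher. Because of this shift, the strata of the complement need not be pure. It is enough to bound a numerical measure of their impurity, which we call the defect.

The main results are the following.

Theorem \ref{main}: purity holds in types $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ and $G_2$.

Theorem \ref{root}: the defect of a stratum of the complement is bounded in terms of the dimension of an ordinary Springer fiber. This bound suffices for $B_2$ and $A_3$, and misses by one for $G_2$ and $A_4$.

Theorem \ref{minimal}: a bound for a loop space attached to the minimal nilpotent orbit, which recovers the missing unit.

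Theorem \ref{compact}: the resulting bound on the weights of the compactly supported cohomology of an affine Springer fiber.

After fixing terminology, we state these results in \S\ref{sec:results}. The formal properties of the defect are collected in \S\ref{sec:defect}. We prove Theorem \ref{root} in \S\ref{sec:descent}, Theorem \ref{minimal} in \S\ref{sec:minimal}, and Theorems \ref{compact} and \ref{main} in \S\ref{sec:proof}. In \S\ref{sec:remarks} we discuss the scope of the results and the origin of some of the techniques.

\subsection{Purity and the notion of defect}\label{ss:defect}

All schemes and ind-schemes over $\C$ are separated and carry their reduced structure. A variety is such a scheme of finite type. Cohomology has rational coefficients. For a variety $Z$, set
\[
\cH^j_c(Z)=\bigoplus_i \mathrm{Gr}^W_{i-j}H^i_c(Z),\qquad \cH_j(Z)=\cH^j_c(Z)^\vee .
\]
These spaces vanish for $j<0$ \cite{De}.

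\begin{defi}
The \emph{defect} of a variety $Z$ is $\delta(Z)=\sup\{j\mid \cH^j_c(Z)\neq0\}$.
\end{defi}

The defect extends in two different ways. If $Z$ is a finite dimensional scheme locally of finite type, we define $\cH_c^j(Z)$ as the colimit over the open subvarieties of $Z$. If $Z$ is an ind-variety, we define $\cH_j(Z)$ as the colimit over its closed subvarieties. We put
\[
\delta_c(Z)=\sup\{j\mid \cH^j_c(Z)\neq0\},\qquad \delta_*(Z)=\sup\{j\mid \cH_j(Z)\neq0\}.
\]
The purity conjecture says that $\delta_*(X^P_\gamma)\le0$. Note that an infinite chain of projective lines has $\delta_*=0$ and $\delta_c=1$.

A \emph{stratification} always means the collection of differences of a finite filtration by closed subsets.

\subsection{The sets $E(C)$}\label{ss:E}

Outside \S\ref{ss:purity} and the first paragraph of \S\ref{ss:end}, the group $G$ is one of
\begin{equation}\label{list}
\SL_2,\quad \SL_3,\quad \SL_4,\quad \SL_5,\quad \mathrm{Sp}_4,\quad G_2 .
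\end{equation}
Let $\ell$ be its rank, $T$ a maximal torus, $LG$ the loop group, $I$ the standard Iwahori subgroup and $\Fl=LG/I$. Write $X_\gamma=X^I_\gamma$. Let $\rho$ be the dimension of the maximal $F$-split torus in the centralizer of $\gamma$.

For $C\subset\fg(F)$, set
\[
E(C)=\{g\in LG\mid \Ad(g^{-1})\gamma\in C\}.
\]
We call $C$ \emph{admissible} if it is bounded, stable under translation by a lattice, and locally closed modulo that lattice. In this case $E(C)$ is stable under right multiplication by a small congruence subgroup $K\triangleleft I$. Moreover, $E(C)/K$ is locally closed in an $I/K$-torsor over $X_{t^m\gamma}$ for $m\gg0$. By \cite{KL}, it is finite dimensional and locally of finite type. We write $\delta_c(E(C))$ for $\delta_c(E(C)/K)$, which does not depend on $K$ (Lemma \ref{formal}).

Fix a rational point $x$ in the interior of the alcove of $I$ such that the numbers $\alpha(x)$, for $\alpha$ a root, are distinct modulo $\Z$. Grade $\fg(F)$ by placing $t^k\fg_\alpha$ in degree $\alpha(x)+k$ and $t^k\Lie T$ in degree $k$. We obtain lattices $\fg_{\ge s}$ and $\fg_{>s}$, with $\fg_{\geq0}=\Lie I$. A nonzero homogeneous piece of non-integral degree is spanned by an \emph{affine root vector} $\be=t^ke$, where $e\in\fg$ is a root vector.

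\section{The main results}\label{sec:results}

\subsection{Purity}\label{ss:purity}

\begin{tm}\label{main} {\bf (Purity of affine Springer fibers)}
Let $G$ be a connected complex reductive group whose simple factors have type $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ or $G_2$. Then $H_i(X^P_\gamma,\Q)$ is pure of weight $-i$, for every regular semisimple $\gamma\in\fg(F)$, every parahoric subgroup $P$ and every $i$.
\end{tm}

This class of groups is stable under passage to endoscopic groups. Hence, for these groups, the formulas for equivariant homology and the endoscopic comparison theorems of \cite{GKM1} hold unconditionally.

A reduced plane curve singularity of multiplicity $n$ has complete local ring $\cO[\gamma]$, for a regular semisimple $\gamma\in\mathfrak{gl}_n(\cO)$. Its fractional ideals are the $\gamma$-stable lattices in $F^n$. We thus have the following special case.

\begin{cor} {\bf (Plane curve singularities)}
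The ind-variety of fractional ideals of a reduced plane curve singularity of multiplicity at most five has pure homology.
\end{cor}

\subsection{The defect along an affine root vector}

For an element $v$ of a reductive Lie algebra $\fh$, set
\[
d(v)=\tfrac12\bigl(\dim \mathfrak z_{\fh}(v)-\rk\fh\bigr),\qquad \bar d(v)=\min\{d(v),5\}.
\]
The number $d(v)$ is the dimension of the Springer fiber of $v$.

\begin{tm}\label{root} {\bf (Defect bound for root vectors)}
If $\be=t^ke$ is an affine root vector of degree $s$, then $\delta_c(E(\be+\fg_{>s}))\le\rho+\bar d(e)$.
\end{tm}

The bound that we shall need is $\rho+\ell$. The relevant numbers are as follows.
\begin{equation}\label{table}
\begin{array}{c|cccccc}
G&\SL_2&\SL_3&\SL_4&\SL_5&\mathrm{Sp}_4&G_2\\ \hline
\ell&1&2&3&4&2&2\\
\bar d(e),\ e\text{ long}&0&1&3&5&2&3\\
\bar d(e),\ e\text{ short}&&&&&1&2
\end{array}
\end{equation}
Thus $\bar d(e)\le\ell$, except for the long roots of $\SL_5$ and $G_2$, where $\bar d(e)=\ell+1$.

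\subsection{The loop space of the minimal slice}

Let $\be=t^ke$ be an affine root vector of degree $s$, with $e$ long. Let $(e,h,f)$ be the $\fsl_2$-triple of the corresponding root, and let $\fg^f$ be the centralizer of $f$. Set
\[
E^\infty=E\bigl(\be+\fg^f(F)+\fg_{>s}\bigr).
\]
The definition of $\delta_*$ is extended to ind-schemes of this kind in \S\ref{ss:cyl}.

\begin{tm}\label{minimal} {\bf (Defect bound for the minimal slice)}
Suppose that $G=\SL_5$, or that $G=G_2$ and $\gamma$ is not equivalued. Then $\delta_*(E^\infty)\le\ell$.
\end{tm}

\subsection{Weights with compact supports}

\begin{tm}\label{compact} {\bf (Defect bound for affine Springer fibers)}
If $G=G_2$, assume that $\gamma$ is not equivalued. Then $\delta_c(X_\gamma)\le\rho$; that is, $H^i_c(X_\gamma)$ has weights at least $i-\rho$.
\end{tm}

The excluded case will not be needed, since it is covered by \cite{GKM2}.

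\section{Defects of varieties and of cylinders}\label{sec:defect}

\subsection{Formal properties}

\begin{lm}\label{formal}
The following hold for finite dimensional schemes locally of finite type.
\begin{enumerate}
\item If $Z'\subset Z$ is closed, with complement $U$, then there is an exact sequence
\[
\cdots\to\cH_c^j(U)\to\cH_c^j(Z)\to\cH_c^j(Z')\to\cH_c^{j+1}(U)\to\cdots.
\]
Hence $\delta_c(Z)\le\max\{\delta_c(U),\delta_c(Z')\}$ and $\delta_c(U)\le\max\{\delta_c(Z),\delta_c(Z')+1\}$.
\item A smooth morphism of finite type whose fibers have the cohomology of a point induces isomorphisms on all $\cH_c^j$.
\item We have $\delta_c(Z\times Z')=\delta_c(Z)+\delta_c(Z')$. If $\widetilde Z\to Z$ is a finite \'etale cover, then $\delta_c(Z)\le\delta_c(\widetilde Z)$.
\item We have $\delta_c(Z)\le\dim Z$.
\item If $P\to Z$ is a torsor under a connected linear algebraic group $J$, then $\delta_c(P)=\delta_c(Z)+\rk J$.
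\end{enumerate}
\end{lm}

\begin{proof}
Part (1) follows from the exactness of $\mathrm{Gr}^W$. In (2), the trace map $Rf_!\Q\to\Q(-n)[-2n]$ is an isomorphism, where $n$ is the relative dimension. Part (3) follows from the K\"unneth formula and transfer.

For (4) we may assume that $Z$ is a variety, and we use induction on the dimension. By (1), we may assume that $Z$ is smooth and affine. Apply (1) again to a smooth projective compactification, which has defect zero.

For (5), suppose first that $J=\Gm$. The Gysin sequence reads
\[
\cH_c^{j-1}(Z)\xrightarrow{c_1}\cH_c^{j-1}(Z)\to\cH_c^j(P)\to\cH_c^j(Z).
\]
Since $c_1$ raises the cohomological degree, it is not surjective on a nonzero $\cH^{j-1}_c(Z)$. This proves (5) for $\Gm$, hence for tori. In general, let $T_J\subset B_J\subset J$ be a maximal torus and a Borel subgroup. Then $\delta_c(P/T_J)=\delta_c(P/B_J)=\delta_c(Z)$, by (2) and the Leray--Hirsch theorem.
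\end{proof}

For example, the complement of a linear subspace in a vector space has defect at most $1$. The same bound holds for a $\Gm$-torsor over a smooth projective variety.

\subsection{Cylinders}\label{ss:cyl}

A \emph{pro-affine bundle} is the limit of a finite or infinite tower $\cdots\to Z_1\to Z_0$ in which each map is a torsor under a vector bundle. A \emph{cylinder} is a scheme $Z$ which is a pro-affine bundle over some variety $Z_0$. We set $\cH_j(Z)=\cH_j(Z_0)$ and $\delta(Z)=\delta(Z_0)$. A constructible locally closed subset of $Z$ is pulled back from some $Z_k$, so it is again a cylinder. We write $\A^\infty$ for a countable product of affine lines.

\begin{lm}\label{indep}
The spaces $\cH_j(Z)$, and their exact sequences for constructible closed subsets, do not depend on the tower.
\end{lm}

\begin{proof}
Let $(Z'_k)$ be a second tower. The map $Z\to Z'_m$ factors through a morphism $u:Z_k\to Z'_m$. Maps from affine schemes to $Z_k$ lift to $Z$, and $Z\to Z'_m$ is formally smooth. Hence $u$ is smooth.

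Let $Y$ be a fiber of $u$. Its preimage in $Z$ is a pro-affine bundle both over $Y$ and over a point. The two towers are isomorphic as pro-varieties, so $Y$ has the cohomology of a point. Now apply Lemma \ref{formal}(2), noting that trace maps are compatible with composition and base change.
\end{proof}

An \emph{ind-cylinder} is an increasing union of cylinders, each closed and constructible in the next. We define its $\cH_j$ as the colimit, and its $\delta_*$ as before. Any two such presentations of an ind-scheme can be interleaved, so these notions are intrinsic. The inequalities in Lemma \ref{formal}(1) hold for $\delta_*$, provided that the closed subset is constructible at each stage. The K\"unneth formula also holds.

The preimages of the Schubert varieties make $LG$ an ind-cylinder. They are pro-affine bundles over $T$-torsors over varieties paved by affine spaces. Therefore
\begin{equation}\label{LG}
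\delta_*(LG)\le\ell .
\end{equation}
The sets $E(C)$, for admissible $C$, and the set $E^\infty$ are ind-cylinders as well.

\begin{lm}\label{frames} {\bf (Spaces of frames)}
Let $S$ be a cylinder. Let $W$ be a projective $\cO_S(\!(t)\!)$-module of rank $m$ with a volume form. Suppose that $W=W_0[t^{-1}]$ for a finite projective $\cO_S[\![t]\!]$-module $W_0$. Then the space of bases of $W$ of volume $1$ is an ind-cylinder with $\delta_*\le\delta(S)+m-1$.
\end{lm}

\begin{proof}
The volume form identifies $\det W_0$ with $t^k\cO_S[\![t]\!]$, where $k$ is locally constant. The bases of $W_0$ of volume $t^k$ form a torsor $P\to S$ under $L^+\SL_m$. The space in question is isomorphic to $P\times^{L^+\SL_m}L\SL_m$.

Exhaust $L\SL_m$ by the preimages of $L^+\SL_m$-stable Schubert varieties. Each of them has defect $m-1$. On its quotient by a congruence subgroup, $L^+\SL_m$ acts through a connected algebraic group $J$, and the induced $J$-torsor descends to a finite level of $S$. Finally, for varieties, Lemma \ref{formal}(3),(5) gives $\delta(P\times^JY)=\delta(P/J)+\delta(Y)$.
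\end{proof}

\section{Graded loop groups and the proof of Theorem \ref{root}}\label{sec:descent}

\subsection{Graded Levi subgroups}\label{ss:graded}

A \emph{graded Levi subgroup} is a pair $(H,\theta)$, where $H\subset G$ is a Levi subgroup and $\theta$ is an automorphism of $H$ of finite order, given by conjugation by an element of $G$. Write $\fh'=[\fh,\fh]$ and $H_0=(H^\theta)^\circ$. For a $\theta$-stable subspace $\fs\subset\fh$ and $d\in\Q$, let $\fs_{[d]}$ be its $\exp(2\pi id)$-eigenspace.

Let $N$ be a multiple of the order of $\theta$, and let $\sigma$ be the automorphism $t^d\mapsto \exp(2\pi id)t^d$ of $\C(\!(t^{1/N})\!)$. Set
\[
LH=\{g\in H(\C(\!(t^{1/N})\!))\mid\sigma(g)=\theta(g)\},\qquad L\fs=\prod_{d\gg-\infty}\fs_{[d]}t^d .
\]
Then $LH$ is the loop group of a reductive $F$-group. The exponent of $t$ defines subspaces $\fs_{>s}$ and $\fs_{\ge s}$, and pro-unipotent subgroups $H_{>d}$ for $d\geq0$. A \emph{graded lattice} in $L\fh'$ is a bounded product of homogeneous subspaces which contains $\fh'_{>d}$ for large $d$.

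Let $\nu$ be a rational cocharacter of $H_0$. Conjugation by $t^\nu$ identifies the loop groups attached to $\theta$ and to $\theta\circ\Ad(\exp 2\pi i\nu)$. It raises the degree of a vector of $\nu$-weight $m$ by $m$. We call this \emph{regrading by $\nu$}. The grading of \S\ref{ss:E} is obtained from $(G,1)$ by regrading by $x$.

In this section, $\gamma\in L\fh'$ is regular semisimple. The set $E(C)\subset LH$, for $C\subset L\fh'$, and the split rank $\rho$ of the centralizer of $\gamma$ are defined as in \S\ref{ss:E}. The finiteness properties recalled there persist, by \cite{KL} applied over $\C(\!(t^{1/N})\!)$.

Suppose that $vt^s+\fh'_{>s}$ contains a conjugate of $\gamma$. For every homogeneous invariant polynomial $p$, the value $p(v)$ is then the coefficient of $t^{s\deg p}$ in $p(\gamma)$. Thus $v$ lies in a fiber of the adjoint quotient which is determined by $\gamma$ and $s$.

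We use the following standard facts.
\begin{itemize}
\item A fiber of the adjoint quotient meets $\fh'_{[s]}$ in finitely many $H_0$-orbits. A nilpotent $e\in\fh'_{[s]}$ lies in an $\fsl_2$-triple with $h\in\fh'_{[0]}$ and $f\in\fh'_{[-s]}$ \cite{Vi}. We allow the triple $(0,0,0)$.
\item Let $\fs=(\fh')^f$ and $v\in e+\fs$. Then $\fh'=[\fh,v]+\fs$ and $d(v)\le d(e)$. The inequality is strict if $v$ is nilpotent and $v\ne e$ \cite[\S7.4]{Sl1}.
\item The intersection $(e+\fs)\cap Hv$ is a smooth symplectic subvariety of the orbit $Hv$, of dimension $2(d(e)-d(v))$ \cite[\S3.1]{GG}.
\end{itemize}

\subsection{Three reduction lemmas}

\begin{lm}\label{thin} {\bf (Restriction to a slice)}
Let $D\subset\fh'_{[s]}$ be locally closed. Let $\fs\subset\fh'$ be a $\theta$-stable subspace with $\fh'=[\fh,v]+\fs$ for all $v\in D$. Let $\fa$ be a graded lattice with $\fs_{>s}\subset\fa\subset\fh'_{>s}$. Then
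\[
\delta_c(E(Dt^s+\fa))=\delta_c(E(Dt^s+\fh'_{>s})).
\]
\end{lm}

\begin{proof}
Consider the pairs $(g,u)\in LH\times H_{>0}$ with $gu\in E(Dt^s+\fa)$. They form a copy of $E(Dt^s+\fa)\times H_{>0}$, which maps to $E(Dt^s+\fh'_{>s})$ by $(g,u)\mapsto g$.

Fix $g$, let $vt^s$ be the leading term of $\Ad(g^{-1})\gamma$, and solve for $u$ one degree at a time. The condition in degree $s+d$, for $d>0$, is an affine-linear equation on the degree $d$ component of $u$. Its linear part is the map $\ad v$ from $\fh_{[d]}$ to the degree $s+d$ part of $\fh'_{>s}/\fa$. This map is surjective by hypothesis. Hence, modulo a small congruence subgroup, $(g,u)\mapsto g$ is a tower of torsors under vector bundles. Lemma \ref{formal}(2) applies.
\end{proof}

Let $D$ be locally closed in a single orbit $H_0v\subset\fh'_{[s]}$, and let $J\subset H_0$ be the stabilizer of $v$. The variety $P=\{u\in H_0\mid\Ad(u^{-1})v\in D\}$ is a $J$-torsor over $D$. We put $\widetilde D=J^\circ\backslash P$, a finite \'etale cover of $D$.

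\begin{lm}\label{orbit} {\bf (Families in one orbit)}
We have
\[
\delta_c(E(Dt^s+\fh'_{>s}))\le\delta(\widetilde D)+\delta_c(E(vt^s+\fh'_{>s})).
\]
\end{lm}

\begin{proof}
Let $Y=E(vt^s+\fh'_{>s})/H_{>0}$. Multiplication makes $Y\times P$ a $J$-torsor over $E(Dt^s+\fh'_{>s})/H_{>0}$. By Lemma \ref{formal}(3),(5), the left-hand side is at most $\delta_c(Y)+\delta(P)-\rk J^\circ=\delta_c(Y)+\delta(\widetilde D)$.
\end{proof}

\begin{lm}\label{levi} {\bf (Removing the semisimple part)}
Let $v=v_{\rm ss}+v_{\rm n}\in\fh'_{[s]}$ be a Jordan decomposition, and let $M=Z_H(v_{\rm ss})$. Suppose that $E(vt^s+\fh'_{>s})$ is not empty. Then there is a regular semisimple $\gamma'\in L\fm'$, with the same $\rho$, such that
\[
E(vt^s+\fh'_{>s})/H_{>0}\;\cong\;E^M(v_{\rm n}t^s+\fm'_{>s})/M_{>0},
\]
where $E^M$ is formed using $(M,\theta)$ and $\gamma'$.
\end{lm}

\begin{proof}
The group $M$ is a $\theta$-stable Levi subgroup, and $\ad v$ is invertible on $\fh/\fm$. By the recursion in the proof of Lemma \ref{thin}, each element of $vt^s+\fh'_{>s}$ is $H_{>0}$-conjugate to an element of $vt^s+\fm_{>s}$. We may therefore assume that $\gamma\in vt^s+\fm_{>s}$. Let $\gamma'$ be its component in $L\fm'$. The right-hand side is then the intersection of the left-hand side with the closed subset $LM/M_{>0}$ of $LH/H_{>0}$.

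It remains to show that $y=\Ad(g^{-1})\gamma\in vt^s+\fm_{>s}$ implies $g\in LM$. Take a faithful representation of $H$. The $c$-eigenspace of $v_{\rm ss}$ is the sum of the eigenspaces of $t^{-s}\gamma$ whose eigenvalues have constant term $c$. The same is true for $t^{-s}y$. Hence $g$ preserves each eigenspace of $v_{\rm ss}$, as required.
\end{proof}

\subsection{Shrinking a Slodowy slice}\label{ss:walls}

Let $e\in\fh'_{[s]}$ be nilpotent, with $e\neq0$ if $H=G$. Choose a graded triple $(e,h,f)$, and put $\fs=(\fh')^f$. Let $S$ be a maximal torus of the centralizer of the triple in $H_0$. Let $\eta$ be a small rational cocharacter of $S$, and put $\nu=h+\eta$. All weights of $\nu$ on $\fs$ are less than $1$.

For $\tau\in\Q$, regrade by $\tau\nu$, and denote the new automorphism by $\theta_\tau$. The element $et^s$ acquires degree $s_\tau=s+2\tau$. Let $\fs(\tau)\subset L\fs$ be the subspace of elements of new degree greater than $s_\tau$. Let $\Sigma_\tau t^{s_\tau}$, with $\Sigma_\tau\subset\fs$, be the piece of $L\fs$ of new degree exactly $s_\tau$.

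Let $Y\in\fs_{[d]}$ have $h$-weight $j$ and $S$-weight $\omega$. Then $Yt^d$ contributes to $\Sigma_\tau$ precisely for
\begin{equation}\label{wall}
\tau=\frac{d-s}{2-j-\langle\omega,\eta\rangle},
\end{equation}
and it lies in $\fs(\tau)$ precisely for the smaller values of $\tau$. Thus $\fs(\tau)$ decreases with $\tau$, and it jumps finitely often in a bounded interval.

Fix a bounded interval. By \eqref{wall}, a \emph{generic} small $\eta$ has the following two properties, for all $\tau\neq0$ in that interval.
\begin{enumerate}
\item[(a)] The weights of $S$ on $\Sigma_\tau$ are positive multiples of one another.
\item[(b)] If $s_\tau\in\Z$, then $S$ acts trivially on $\Sigma_\tau$.
\end{enumerate}

\begin{lm}\label{key} {\bf (The strata of a slice)}
Let $\eta$ and $\tau\ne0$ be as above. Let $v\in e+\Sigma_\tau$ with $v\ne e$. Let $D$ be the intersection of $e+\Sigma_\tau$ with the $(H^{\theta_\tau})^\circ$-orbit of $v$. Then
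\[
\delta(\widetilde D)+\bar d(v)\le\bar d(e).
\]
\end{lm}

\begin{proof}
Since $d(v)\le d(e)$, there is nothing to prove if $D$ is finite. In general $\delta(\widetilde D)\le\dim D$.

\smallskip
\noindent\emph{Case 1: $d(e)>5$.} Then $G=\SL_5$ and $d(e)=6$. Either $H=G$ and $e$ has rank one, or $H$ has type $A_3$ and $e=0$. In both cases $\theta$ is inner on $H$, and $S$ is a maximal torus of the centralizer of the triple in $H$. The nonzero weights of $S$ on $\fs$ have multiplicity one and form a root system of type $A_3$.

By (a), either $S$ acts trivially on $\Sigma_\tau$, or $\Sigma_\tau$ is a line of nonzero weight. In the first situation, $e+\Sigma_\tau$ lies in a Kostant slice of $\mathfrak z_\fh(S)$, so $D$ is finite. In the second, $\dim D\le1$, and $v$ is nilpotent because $e\in\overline{Sv}$. Its orbit is larger than that of $e$. The next nilpotent orbit has $d=4$ in $\fsl_5$ and $d=3$ in $\fsl_4$. So $\dim D+d(v)\le5$.

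\smallskip
\noindent\emph{Case 2: $d(e)\le5$ and $s_\tau\notin\Z$.} Now $v$ is orthogonal to $\fh^{\theta_\tau}$ for the Killing form of $\fg$. Hence its $(H^{\theta_\tau})^\circ$-orbit is isotropic in $Hv$. So $D$ is isotropic in the symplectic variety $(e+\fs)\cap Hv$, and $\dim D\le d(e)-d(v)$.

\smallskip
\noindent\emph{Case 3: $d(e)\le5$ and $s_\tau\in\Z$.} The reductive Lie algebra $\fl=(\fh')^{\theta_\tau}$ contains the triple, and $\Sigma_\tau=\fl^f$. By (b), $S$ acts trivially on $\fl^f$, hence on $\fl$. An element of $\fl$ centralizing the triple is thus fixed by $\nu$, hence by $\theta$. By the maximality of $S$, it lies in $\Lie S$, so it is central in $\fl$. In other words, $e$ is distinguished in $\fl$.

If $G=\SL_n$, then $\fh^{\theta_\tau}$ is reductive and is the centralizer of a set of matrices. So the simple factors of $\fl$ have type $A$. If $\ell=2$, they have rank at most two. Distinguished nilpotent elements are regular in types $A$ and $B_2$. If $e$ is regular in $\fl$, then $e+\Sigma_\tau$ is a Kostant slice and $D$ is a point.

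One possibility is left: $\fl=\fg$ has type $G_2$ and $e$ is subregular, so that $d(e)=1$. If $D$ is infinite, then $v$ is regular. Its centralizer is connected, because $G_2$ is adjoint \cite{Ko}. Thus $\widetilde D=D$, and we must show that $\delta(D)\le1$.

Let $\mathcal S$ be the preimage of $e+\fs$ in the Grothendieck resolution. It is smooth, and proper over $e+\fs$. The standard $\Gm$-action contracts $e+\fs$ to $e$ and lifts to $\mathcal S$. Therefore restriction to the Springer fiber of $e$ is an isomorphism in cohomology; see \cite{Sp}, or the retraction lemma \cite[Lemma 6.1.1]{dCHL}. Since $\mathcal S$ is smooth and the Springer fiber is projective, $H^*(\mathcal S)$ is pure.

The morphism $\mathcal S\to\Lie T$ is smooth and topologically trivial \cite{Sl2}. Hence each fiber $\mathcal S_c$ has pure cohomology, and $\delta(\mathcal S_c)=0$ by Poincar\'e duality. For suitable $c$, the surface $D$ is the complement in $\mathcal S_c$ of finitely many disjoint trees of projective lines. These have defect zero, so $\delta(D)\le1$.
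\end{proof}

\subsection{Proof of Theorem \ref{root}}

Theorem \ref{root} is a special case of the next statement.

\begin{pr}\label{descent}
Let $(H,\theta)$ be a graded Levi subgroup, and let $v\in\fh'_{[s]}$, with $v\ne0$ if $H=G$. Then $\delta_c(E(vt^s+\fh'_{>s}))\le\rho+\bar d(v)$.
\end{pr}

\begin{proof}
We use induction on $\dim H$. If $H$ is a torus, then $LH/H_{>0}$ is a disjoint union of copies of $H^\theta$, which has dimension $\rho$. Assume that $H$ is not a torus. If $v$ is not nilpotent, apply Lemma \ref{levi}, noting that $d(v)$ computed in $\fh$ equals $d(v_{\rm n})$ computed in $\fm$.

For nilpotent $v=e$, we use a second induction, on $d(e)$, for all $\theta$ and $s$ at once. Keep the notation of \S\ref{ss:walls}. Let $\tau_1<\tau_2$, and assume that $\Sigma_0=0$ if $0\in(\tau_1,\tau_2]$. Choose $\eta$ generic for $[\tau_1,\tau_2]$. Let $\fb\subset L\fh'$ be a $\nu$-stable graded lattice which has new degree greater than $s_\tau$ for every $\tau\in[\tau_1,\tau_2]$. Set
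\[
C(\tau)=et^s+\fs(\tau)+\fb .
\]
The set $C(\tau_1)\setminus C(\tau_2)$ has a stratification indexed by the $\tau\in(\tau_1,\tau_2]$ with $\Sigma_\tau\ne0$. After regrading by $\tau\nu$, the stratum indexed by $\tau$ is
\[
\bigl(e+(\Sigma_\tau\setminus0)\bigr)t^{s_\tau}+\fs(\tau)+\fb .
\]
Only leading terms in one fiber of the adjoint quotient contribute to $E$. These form finitely many subvarieties $D$ of the kind considered in Lemma \ref{key}. An element $v'\in D$ is either not nilpotent or satisfies $d(v')<d(e)$, so the proposition is known for $v'$. By Lemmas \ref{thin}, \ref{orbit} and \ref{key}, the part of $E$ lying over $D$ has
\[
\delta_c\le\delta(\widetilde D)+\rho+\bar d(v')\le\rho+\bar d(e).
\]
Consequently
\begin{equation}\label{diff}
\delta_c\bigl(E(C(\tau_1)\setminus C(\tau_2))\bigr)\le\rho+\bar d(e).
\end{equation}

Take $\tau_1=0$, and take $\tau_2$ so large that $s_{\tau_2}$ exceeds the valuations of the roots on $\gamma$. Then $E(C(\tau_2))$ is empty. Take $\fb=\fh'_{>d}$ with $d\gg0$. By Lemma \ref{thin}, the left-hand side of \eqref{diff} equals $\delta_c(E(et^s+\fh'_{>s}))$.
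\end{proof}

\begin{cor}\label{enlarge}
Let $\be=t^ke$ be an affine root vector of degree $s$, with $e$ long. There are closed admissible sets $C_0=\be+\fg_{>s}\subset C_1\subset\cdots$ which are cofinal among the bounded subsets of $\be+\fg^f(F)+\fg_{>s}$, and which satisfy $\delta_c(E(C_i\setminus C_0))\le\rho+\bar d(e)$.
\end{cor}

\begin{proof}
By the choice of $x$, we have $\Sigma_0=0$. The weights of $h$ on $\fg$ are at most $2$, and the space of weight $2$ is $\C e$. So all weights of $\nu$ are at most $2$, for small $\eta$. Hence $\fb=\fg_{>s}$ has new degree greater than $s_\tau$ for all $\tau\le0$. Apply \eqref{diff} with $\tau_2=0$ and with $\tau_1$ tending rapidly to $-\infty$, choosing a generic small $\eta$ each time.
\end{proof}

\section{Proof of Theorem \ref{minimal}}\label{sec:minimal}

\subsection{A model for $E^\infty$}\label{ss:model}

After multiplying $\gamma$ by a power of $t$, we may assume that $\be=e$. Normalize the invariant form by $\langle e,f\rangle=1$. Let $\fg(j)$ be the $j$-eigenspace of $\ad h$. Then
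\[
\fg=\fg^f\oplus\C h\oplus\fg(1)\oplus\C e .
\]
The group $U=\exp(\fg(-1)\oplus\C f)$ fixes $f$. Define an $F$-variety
\[
N_\gamma=\{gU\in G_F/U_F\mid\langle\Ad(g)f,\gamma\rangle=1\}.
\]

Suppose that the $e$-coordinate $\langle y,f\rangle$ of an element $y$ is invertible. Since $\ad e$ maps $\fg(-1)$ isomorphically to $\fg(1)$, and $\C f$ isomorphically to $\C h$, there is a unique $u\in U$ for which $\Ad(u)y$ has a prescribed component in $\C h\oplus\fg(1)$. In particular, $N_\gamma$ is affine: it is isomorphic to $\{g\mid\Ad(g^{-1})\gamma\in e+\fg^f\}$.

For $g\in E^\infty$, the $e$-coordinate of $\Ad(g^{-1})\gamma$ ranges over $1+t\cO$, and its component in $\C h\oplus\fg(1)$ ranges over a lattice. The $e$-coordinate can be normalized to $1$ using the cocharacter $h$, since elements of $1+t\cO$ have unique square roots in $1+t\cO$. We obtain an isomorphism
\begin{equation}\label{model}
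E^\infty\cong LN_\gamma\times\A^\infty,
\end{equation}
where $LN_\gamma$ is the loop space of $N_\gamma$. This construction applies to arbitrary elements of $\fg(F)$, and to families of them. Below we suppress the factor $\A^\infty$. All our strata are defined, on bounded subsets, by conditions on finitely many coefficients, so they are constructible.

\subsection{The case of $\SL_n$}

The argument works for every $n\ge3$. Write $V=F^n=\prod_iF_i$, where the $F_i$ are finite extensions of $F$ and $\gamma$ acts by multiplication by $(\gamma_i)$. Writing $\Ad(g)f=v\otimes\varphi$, we see that $N_\gamma$ parametrizes the following data:
\begin{itemize}
\item a pair $(v,\varphi)\in V\times V^\vee$ with $\varphi(v)=0$ and $\varphi(\gamma v)=1$;
\item a basis of volume $1$ of $W=\ker\varphi/Fv\cong V/(Fv+F\gamma v)$.
\end{itemize}
Put $|v|=\min_i\val v_i$ and $|\varphi|=\min_{u\ne0}(\val\varphi(u)-|u|)$. The space of pairs is exhausted by the closed subsets on which $|v|,|\varphi|\ge-M$. By Lemma \ref{frames}, it suffices to stratify each of them by cylinders of defect at most $2$, over which $W$ has a projective lattice. Indeed, this gives $\delta_*(E^\infty)\le2+(n-3)=\ell$.

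Let $c_i=\mathrm{tr}_{F_i/F}(\gamma_i)/[F_i:F]$. Attach to $v$ the number $a=|v|$, the first index $i$ with $\val v_i=a$, and the number $b=|w|$, where $w=(\gamma-c_i)v$. The equations read $\varphi(v)=0$ and $\varphi(w)=1$, so $b\le M$. Also $a\ge-M$, and $b-a$ is bounded below. Hence finitely many triples $(a,i,b)$ occur. Ordered lexicographically, they define a stratification.

The vectors $v$ with given $(a,i,b)$ form a product of two sets. The component $v_i$ ranges over the elements of valuation $a$, which form $\Gm\times\A^\infty$. The remaining components range over a lattice, a lattice minus a subspace, or the empty set, according as $a+\val(\gamma_i-c_i)$ is equal to, greater than, or less than $b$. So these vectors form a cylinder of defect at most $2$.

The element $\gamma_i-c_i$ has trace zero. It is therefore zero or has non-integral valuation. It follows that
\[
|pv+qw|=\min\{|pv|,|qw|\}\qquad(p,q\in F).
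\]
Indeed, only the case $|pv|=|qw|$ needs checking, and there one looks at the $i$-th component.

This orthogonality has two consequences. First, the $\cO$-linear map
\[
\{\varphi\mid|\varphi|\ge-M\}\longrightarrow t^{\lceil a-M\rceil}\cO\oplus t^{\lceil b-M\rceil}\cO,\qquad\varphi\mapsto(\varphi(v),\varphi(w)),
\]
is surjective for each $v$. So the stratum is a pro-affine bundle over the cylinder of vectors $v$. Second, $t^{\lceil-a\rceil}v$ and $t^{\lceil-b\rceil}w$ span a direct summand of the lattice $\{u\mid|u|\ge0\}$, for each $v$. The quotient is the required projective lattice in $W$. This proves the theorem for $\SL_n$.

\subsection{The case of $G_2$: preliminaries}\label{ss:G2}

Let $\mathbb O\subset\fg$ be the minimal nilpotent orbit, of dimension $6$. Let $V$ be the space of traceless octonions, so that $\fg\subset\bigwedge^2V$. Recall that $G/U$ is the variety of linearly independent pairs $v,w\in V$ with $v^2=w^2=vw=0$. The map $gU\mapsto\Ad(g)f$ is $(v,w)\mapsto v\wedge w$. Thus $N_\gamma$ lies over
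\[
B_\gamma=\{\xi\in\mathbb O_F\mid\langle\xi,\gamma\rangle=1\},
\]
and it parametrizes the bases of volume $1$ of the plane $W$ determined by $\xi$.

The roots whose valuation on $\gamma$ is not minimal form a nonempty proper Levi subsystem $\{\pm\alpha\}$. Let $\beta$ be a root orthogonal to $\alpha$. Let $\fsl_2^\alpha$ and $\fsl_2^\beta$ be the corresponding commuting subalgebras, with standard bases $(e_\alpha,h_\alpha,f_\alpha)$ and $(e_\beta,h_\beta,f_\beta)$. Over $\bar F$, the element $\gamma$ is conjugate to $ah_\alpha+bh_\beta$, with $\val a>\val b$. The Galois group preserves $\{\pm\alpha\}$, so $a^2,b^2\in F^\times$.

Up to isomorphism, $LN_\gamma$ does not change if we multiply $\gamma$ by an element of $F^\times$, or if we change the uniformizer. We may thus assume that $b=t^r$ and $a=t^{r+k/2}$, where $r\in\{0,\frac12\}$ and $k\ge1$ is an integer.

Regrade $(G,1)$ by $(\alpha^\vee+\beta^\vee)/4$. The resulting $\theta$ is an involution. We have $h_\alpha,h_\beta\in\fg_{[0]}$ and $e_\alpha,f_\alpha,e_\beta,f_\beta\in\fg_{[1/2]}$. Tori over $F$ have trivial $H^1$, so geometrically conjugate regular semisimple elements are conjugate over $F$. Hence we may assume that $\gamma=\gamma(1)$, where
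\begin{equation}\label{family}
\gamma(\lambda)=t^r\bigl(\gamma_0+\lambda^kt^{k/2}\gamma_1\bigr)\qquad(\lambda\in\C).
\end{equation}
Here $\gamma_0\in\{h_\beta,e_\beta+f_\beta\}$ lies in $\fg_{[r]}$, and $\gamma_1\in\{h_\alpha,e_\alpha+f_\alpha\}$ lies in $\fg_{[r+k/2]}$.

For $d\in\frac12\Z$, let $\Pi_d=\mathbb P(\mathbb O\cap\fg_{[d]})$. It is a union of components of the fixed locus of $\theta$ on $\mathbb P(\mathbb O)$, so it is smooth and projective. We have $\dim\Pi_d\le2$. Indeed, $\mathbb O\cap\fg_{[1/2]}$ is isotropic in $\mathbb O$. The algebra $\fg_{[0]}$ is conjugate to $\fsl_2^\alpha\oplus\fsl_2^\beta$, and its four-dimensional nilpotent orbit does not lie in $\mathbb O$, since its closure contains a short root vector.

Write a point of $LB_{\gamma(\lambda)}$ as $\xi=\xi_0t^d+\cdots$ with $\xi_0\ne0$. Then $\xi_0\in\mathbb O\cap\fg_{[d]}$ and $d\le-r$. The conditions $d\ge-M$ give an exhaustion by closed subsets, each stratified by $d$. For fixed $d$, the series $t^{-d}\xi$ is an arc in $\mathbb O$. It determines a rank two direct summand of $V[\![t^{1/2}]\!]$, whose invariants under $\theta^{-1}\sigma$ form a projective lattice in $W$. So Lemma \ref{frames} applies to any cylinder on which $d$ is constant, and the passage from $LB$ to $LN$ raises the defect by at most $1$.

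Call $\xi_0$ \emph{critical} if $[\xi_0,\gamma_0]=0$. Since $\xi_0$ is nilpotent, this means that $\xi_0\in\fsl_2^\alpha$. If $\alpha$ is short, there are no critical points. If $\alpha$ is long, they occur only for $d\notin\Z$, and they are the multiples of $e_\alpha$ and of $f_\alpha$.

Let $Y_d$ be the variety of noncritical $\xi_0\in\mathbb O\cap\fg_{[d]}$ such that $\langle\xi_0,\gamma_0\rangle=0$ if $d<-r$, and $\langle\xi_0,\gamma_0\rangle=1$ if $d=-r$.

\begin{lm}\label{noncrit}
The pairs $(\lambda,\xi)$, where $\xi\in LB_{\gamma(\lambda)}$ has valuation $d$ and noncritical leading term, form a pro-affine bundle over $\A^1\times Y_d$. We have $\delta(Y_d)\le2$. If $\alpha$ is short, then $\delta(Y_d)\le1$.
\end{lm}

\begin{proof}
Since $\mathbb O$ is smooth, the coefficient of $t^{d+j}$ in $\xi$, given the previous ones, ranges over a torsor under $T_{\xi_0}\mathbb O\cap\fg_{[d+j]}$. The linear form $\langle\cdot,\gamma_0\rangle$ is nonzero on $T_{\xi_0}\mathbb O=[\fg,\xi_0]$. It is therefore nonzero on this eigenspace whenever $d+j+r\in\Z$. These are exactly the orders in which $\langle\xi,\gamma(\lambda)\rangle=1$ imposes a condition. This proves the first assertion.

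Let $\Pi'_d\subset\Pi_d$ be the zero locus of $\langle\cdot,\gamma_0\rangle$. Each component of $\Pi_d$ is contained in $\Pi'_d$ or meets it in dimension at most $1$. So $\Pi'_d$ with finitely many points removed has defect at most $1$. For $d<-r$, the variety $Y_d$ is a $\Gm$-torsor over such a set. For $d=-r$, it is open in $\Pi_d$. In both cases $\delta(Y_d)\le2$.

If $\alpha$ is short, then $\Pi'_d$ is smooth, by the computation of the differential above. So $Y_d$ is a $\Gm$-torsor over $\Pi'_d$, or it is $\Pi_d\setminus\Pi'_d$. In both cases $\delta(Y_d)\le1$.
\end{proof}

Taking $\lambda=1$, we obtain Theorem \ref{minimal} when $\alpha$ is short.

\subsection{The case of $G_2$: contraction to the leading term}

Assume that $\alpha$ is long. Let $\mathcal B\to\A^1$ and $\mathcal N\to\A^1$ be the families with fibers $LB_{\gamma(\lambda)}$ and $LN_{\gamma(\lambda)}$.

The loop rotation $t^{1/2}\mapsto\lambda t^{1/2}$ takes $\gamma(1)$ to $\lambda^{2r}\gamma(\lambda)$. Combined with a rescaling of the vector $v$, it gives an isomorphism
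\begin{equation}\label{trivial}
\mathcal N\setminus LN_{\gamma(0)}\cong\Gm\times LN_\gamma .
\end{equation}
We bound the defects of the special fiber and of the total space.

\begin{lm}\label{special}
There is an isomorphism $N_{\gamma(0)}\cong\SL_2\times\SL_2\times\A^2$ over $F$. Hence $\delta_*(LN_{\gamma(0)})\le2$.
\end{lm}

\begin{proof}
Undo the regrading, so that $\gamma(0)$ is a nonzero element of $\fsl_2^\beta(F)$. Realize the octonions as pairs of $2\times2$ matrices, with product
\[
(a,b)(a',b')=(aa'+\overline{b'}b,\;b'a+b\overline{a'}),
\]
where the bar denotes the adjugate. The long root subgroup $\SL_2^\alpha$ acts by $(a,b)\mapsto(a,qb)$. The short root subgroup $\SL_2^\beta$ acts by $(a,b)\mapsto(pap^{-1},bp^{-1})$.

Write $v=(a,b)$ and $w=(a',b')$, with $a,a'\in\fsl_2$. The map $\fg\to\bigwedge^2V\to\bigwedge^2\fsl_2\cong\fsl_2$ is nonzero and equivariant for both subgroups. It is therefore a multiple of the orthogonal projection to $\fsl_2^\beta$. Up to a nonzero constant, the equation of $N_{\gamma(0)}$ is thus
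\[
\mathrm{tr}([a,a']\gamma(0))=1 .
\]
The left-hand side is an alternating form of rank two on $\fsl_2$. So the solutions $(a,a')$ form $\SL_2\times\A^2$. The group $\SL_2$ of changes of the basis $(v,w)$ acts freely on it, with quotient $\A^2$.

Fix a geometric point $(a,a')$. After a change of basis, $a$ is invertible. The equations $v^2=w^2=vw=0$ read
\[
\det b=\det a,\qquad\det b'=\det a',\qquad b'a=ba',\qquad aa'+\overline{b'}b=0 .
\]
The first and third equations imply the other two, because $\bar a=-a$ and $\overline{a'}=-a'$. So $\SL_2^\alpha$ acts simply transitively on the solutions $(b,b')$.

Hence $N_{\gamma(0)}\to\A^2_F$ is a torsor under $\SL_2\times\SL_2$. It is trivial, because vector bundles on the affine plane are trivial \cite{Se}. The last assertion follows from \eqref{LG} and the K\"unneth formula.
\end{proof}

\begin{lm}\label{total}
We have $\delta_*(\mathcal N)\le3$.
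\end{lm}

\begin{proof}
By Lemmas \ref{frames} and \ref{noncrit}, it suffices to show that the part of $\mathcal B$ where $\xi$ has valuation $d$ and critical leading term is a cylinder of defect at most $2$. By symmetry we may assume that $\xi_0\in\C^\times e_\alpha$.

Let $\fg(-1)$ now denote the $(-1)$-eigenspace of $\ad h_\alpha$. The big cell of $\mathbb O$ gives unique coordinates
\[
\xi=c\cdot\Ad(\exp(z+uf_\alpha))e_\alpha,\qquad c\in t^d\cO^\times,\quad z\in\fg(-1)_{>0},\quad u\in t^{1/2}\cO .
\]
The component of $\Ad(\exp z)e_\alpha$ in $\fsl_2^\alpha$ is $e_\alpha+P(z)f_\alpha$, for a quartic form $P$. Therefore
\[
\langle\xi,\gamma(\lambda)\rangle=c\,t^r\,\Phi,\qquad\Phi=Q(z)+\lambda^kt^{k/2}\psi,
\]
where $Q(z)=\frac12\langle e_\alpha,[z,[z,\gamma_0]]\rangle$ and
\[
\psi=\begin{cases}-2u&\text{if }\gamma_1=h_\alpha,\\ 1-u^2+P(z)&\text{if }\gamma_1=e_\alpha+f_\alpha.\end{cases}
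\]

The quadratic form $Q$ is nondegenerate, since $\ad\gamma_0$ is invertible on $\fg(-1)$. The exponents in $\Phi$ lie in $r+\frac12+\Z$. Write $z=\sum_{j>0}z_jt^j$, where $z_j$ lies in the plane $\fg(-1)_{[j]}$. The form $Q$ pairs $\fg(-1)_{[j]}$ with $\fg(-1)_{[j']}$ perfectly if $j+j'\in r+\frac12+\Z$, and trivially otherwise. In particular,
\[
\Gamma_j=\{z_j\ne0\mid Q(z_j)=0\}
\]
is a punctured plane or two copies of $\Gm$. It has defect $1$.

The equation $ct^r\Phi=1$ determines $c$. So our set is isomorphic to $\{(\lambda,z,u)\mid\val\Phi=-d-r\}$. Put $J_n=\{(\lambda,z,u)\mid\val\Phi\ge n\}$. By Lemma \ref{formal}(1), it suffices to prove that $\delta(J_n)\le1$ for all $n$.

We shall use the following remark.
\begin{enumerate}
\item[$(*)$] Suppose that $\val z=j$. For $i>0$ with $2j+i\in r+\frac12+\Z$, the coefficient of $t^{2j+i}$ in $\Phi$ is a nonzero linear form in $z_{j+i}$, plus terms involving only $\lambda$, $u$ and earlier coefficients of $z$.
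\end{enumerate}
Put $m=(k+1)/2$ if $\psi=-2u$, and $m=k/2$ otherwise. Thus $\val(t^{k/2}\psi)\ge m$.

For $2j<\min\{m,n\}$, the part of $J_n$ with $\val z=j$ is a pro-affine bundle over $\A^1\times\Gamma_j$, by $(*)$. If $n\le m$, the rest of $J_n$ is an affine space, and we are done. Assume that $n>m$. It remains to treat the closed subset of $J_n$ on which $2\val z\ge m$.

We first consider its part with $\lambda=0$, where $\Phi=Q(z)$. By $(*)$, this part is stratified by pro-affine bundles over the $\Gamma_j$ with $m\le2j<n$, and by one affine space. All these strata have defect at most $1$.

Suppose that $\psi=-2u$. For $\lambda\ne0$, the condition $\val\Phi\ge n$ determines finitely many coefficients of $u$ and imposes nothing else. We get $\Gm\times\A^\infty$, and we are done.

Suppose that $\psi=1-u^2+P(z)$. The first equation is $Q(z_{m/2})+\lambda^k=0$, where $z_{m/2}=0$ if $m\notin\Z$. If $z_{m/2}=0$, then $\lambda=0$, and we obtain a union of strata treated above. By $(*)$, the part with $z_{m/2}\ne0$ is a pro-affine bundle over
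\[
\{(\lambda,z_{m/2})\mid z_{m/2}\ne0,\ Q(z_{m/2})+\lambda^k=0\}.
\]
This is a punctured plane if $Q$ vanishes on $\fg(-1)_{[m/2]}$. Otherwise it is the quotient of a punctured plane by a free action of $\Z/k$. It has defect at most $1$ in both cases.
\end{proof}

By Lemmas \ref{special} and \ref{total} and Lemma \ref{formal}(1), the left-hand side of \eqref{trivial} has $\delta_*\le3$. The K\"unneth formula gives $\delta_*(LN_\gamma)\le2=\ell$. This completes the proof of Theorem \ref{minimal}.\qed

\section{Proofs of Theorems \ref{compact} and \ref{main}}\label{sec:proof}

\subsection{Duality over the lattice of translations}

Let $A$ be the maximal $F$-split torus in the centralizer of $\gamma$. Conjugating $\gamma$, we may assume that $A\subset T$. The lattice $\Lambda=X_*(A)\cong\Z^\rho$ acts on the left, with $\lambda$ acting as $\lambda(t)$. By \cite[\S\S2--3]{KL}, it acts freely on each $X_{t^m\gamma}$, and $X_{t^m\gamma}\to\Lambda\backslash X_{t^m\gamma}$ is an \'etale Galois covering of a complete variety.

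Put $R=\Q[\Lambda]$. This is a regular Noetherian ring of global dimension $\rho$.

\begin{lm}\label{duality}
Let $Z$ be $X_\gamma$, or $E(C)/K$ with $C$ admissible. The $R$-modules $\cH_j(Z)$ are finitely generated, and there is a spectral sequence
\begin{equation}\label{ss}
E_2^{p,j}=\Ext^p_R(\cH_j(Z),R)\Longrightarrow\cH_c^{p+j}(Z).
\end{equation}
Given a finite chain of closed inclusions of sets $C$, and a common $K$, these spectral sequences can be chosen compatibly.
\end{lm}

\begin{proof}
Choose a compactification of the variety $\Lambda\backslash Z$ which maps to $\Lambda\backslash X_{t^m\gamma}$. The $\Lambda$-torsor $Z$ extends to it. Choose compatible proper hypercovers $Y_\bullet$ and $Y'_\bullet$ of the compactification and of its boundary, by smooth projective varieties \cite{De}.

An \'etale $\Lambda$-torsor over a normal variety is trivial. So the pulled back hypercovers have terms $\widetilde Y_p\cong\Lambda\times Y_p$ and $\widetilde Y'_p\cong\Lambda\times Y'_p$. The mapping cone $W$, with
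\[
W_p=H_*(\widetilde Y_p)\oplus H_*(\widetilde Y'_{p-1}),
\]
is a complex of finitely generated free $R$-modules.

The descent spectral sequence for homology relative to the boundary has first page $W$. The one for $H^*_c(Z)$ has first page $\Hom_R(W,R)$. Both are spectral sequences of filtered colimits of mixed Hodge structures. Their rows are pure of distinct weights, so they degenerate on the second page. This gives
\[
H_j(W)=\cH_j(Z),\qquad H^j(\Hom_R(W,R))=\cH^j_c(Z),
\]
and \eqref{ss} is the universal coefficient spectral sequence of $W$. For a chain, take closures in one compactification and choose compatible hypercovers.
\end{proof}

\begin{pr}\label{ambient} {\bf (Comparison with an ambient space)}
Let $C_0\subset C_1\subset\cdots$ be closed admissible sets which are cofinal among the bounded subsets of their union $C_\infty$. Assume that $E(C_\infty)$ is an ind-cylinder, and that
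\[
\delta_*(E(C_\infty))\le b,\qquad\delta_c(E(C_i\setminus C_0))\le\rho+b+1\quad\text{for all }i.
\]
Then $\delta_c(E(C_0))\le\rho+b$.
\end{pr}

\begin{proof}
For each $i$, the module $\bigoplus_{j>b}\cH_j(E(C_i))$ is finitely generated over $R$, and its colimit over $i$ is zero. After passing to a subsequence, all transition maps are therefore zero.

Choose a common $K$ for $C_0,\dots,C_{\rho+1}$, and put $Z_i=E(C_i)/K$. Let $n>\rho+b$. The terms $E_2^{p,j}$ of \eqref{ss} vanish unless $0\le p\le\rho$. Hence restriction from $Z_{i+1}$ to $Z_i$ is zero on all terms of total degree $n$. It thus shifts the induced filtration on $\cH^n_c$ by one step. This filtration has $\rho+1$ steps, so the composite $\cH^n_c(Z_{\rho+1})\to\cH^n_c(Z_0)$ is zero.

On the other hand, this composite is surjective, because $\cH_c^{n+1}(Z_{\rho+1}\setminus Z_0)=0$. Therefore $\cH^n_c(Z_0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{compact}}

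We first show that every affine root vector $\be=t^ke$, of degree $s$, satisfies
\begin{equation}\label{sharp}
\delta_c(E(\be+\fg_{>s}))\le\rho+\ell .
\end{equation}
If $\bar d(e)\le\ell$, this is Theorem \ref{root}. Otherwise, by \eqref{table}, $G$ is $\SL_5$ or $G_2$, the vector $e$ is long, and $\bar d(e)=\ell+1$. In this case apply Proposition \ref{ambient} to the sets of Corollary \ref{enlarge}, with $b=\ell$. Its first hypothesis is Theorem \ref{minimal}.

We may assume that $X_\gamma$ is not empty. Then all invariant polynomials take integral values on $\gamma$. Put $C_i=\fg_{\ge-i}$. The set $C_i\setminus C_0$ is stratified by the sets $\fg_{\ge s}\setminus\fg_{>s}$ with $-i\le s<0$.

A conjugate of $\gamma$ in such a stratum has nilpotent leading term. This is impossible for $s\in\Z$, since the leading term then lies in $\Lie T\setminus0$. For $s\notin\Z$, a nonempty stratum has the form $\C^\times\be+\fg_{>s}$. Lemma \ref{orbit} and \eqref{sharp} now give
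\[
\delta_c(E(C_i\setminus C_0))\le\rho+\ell+1 .
\]
Here $E(C_\infty)=LG$. By \eqref{LG} and Proposition \ref{ambient}, we get $\delta_c(E(\Lie I))\le\rho+\ell$. Finally, $E(\Lie I)/K$ is an $I/K$-torsor over $X_\gamma$, and $I/K$ is connected of rank $\ell$. Lemma \ref{formal}(5) gives $\delta_c(X_\gamma)\le\rho$.\qed

\subsection{Proof of Theorem \ref{main}}\label{ss:end}

We may assume that $I\subset P$. The map $\pi:X_\gamma\to X^P_\gamma$ is a base change of the Grothendieck resolution for the reductive quotient of $P$. So $\Q$ is a direct summand of $R\pi_*\Q$, and $H_*(X_\gamma)\to H_*(X_\gamma^P)$ is surjective. We may therefore take $P=I$. If $X_\gamma$ is not empty, it is a disjoint union of products of affine Springer fibers for the simply connected simple factors of $G$. Thus we may assume that $G$ is in the list \eqref{list}.

By \cite{GKM2}, we may assume that $\gamma$ is not equivalued. By induction on the rank, the theorem holds for all proper Levi subgroups of $G$. Write $X=X_\gamma$.

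\begin{lm}\label{finite}
For $j\ge1$, the vector space $\cH_j(X)$ is finite dimensional.
\end{lm}

\begin{proof}
Suppose not. Then the support of the finitely generated $R$-module $\cH_j(X)$ contains an integral curve. Let $\mathbb K$ be its function field. There is a nonzero $R$-linear map $\phi:\cH_j(X)\to\mathbb K$. A point at infinity of the curve gives a discrete valuation of $\mathbb K$ whose restriction $\chi:\Lambda\to\Z$ is nonzero.

Put $\Lambda_+=\{\lambda\mid\chi(\lambda)\ge0\}$ and $R_+=\Q[\Lambda_+]$. The ring $R_+$ is Noetherian. We shall prove that $\cH_j(X)$ is finitely generated over $R_+$. The valuation is then bounded below on the image of $\phi$. This is absurd, because the image is nonzero and $\Lambda$-stable.

Embed $\Fl$ in the projective space of an integrable highest weight module. For $\mu\in X_*(A)$ and $y\in\Fl$, let $w_\mu(y)$ be the smallest $\mu$-weight occurring in the homogeneous coordinates of $y$. We have
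\[
w_\mu(\lambda(t)y)=w_\mu(y)+c\,(\lambda,\mu),
\]
where $(\ ,\ )$ is the invariant form and $c\ne0$ is a constant. Choose $\mu$ such that $c\,(\cdot,\mu)$ is a positive multiple of $\chi$. The subsets $X_{\ge n}=\{y\in X\mid w_\mu(y)\ge n\}$ are closed, and they exhaust $X$.

The centralizer $L$ of $\mu$ is a proper Levi subgroup, and $\gamma\in\Lie L(F)$. The fixed locus $X^\mu$ is a disjoint union of affine Springer fibers for the derived group of $L$. So it has pure homology.

The map $y\mapsto\lim_{a\to0}\mu(a)y$ is a morphism from $X_{\ge n}\setminus X_{\ge n+1}$ onto an open and closed subset of $X^\mu$. It is an iterated bundle of affine spaces; cf.\ \cite[\S5]{KL}. Indeed, let $N\subset G$ be the unipotent subgroup contracted by $\mu$. The fiber over $y_0$ is $X\cap N(F)y_0$. Filter $N$ by the weights of $\mu$. On each subquotient $\mathfrak n_i$, the equations are affine-linear, with linear part $\ad\gamma$ acting on $\mathfrak n_i(F)$ modulo a stable lattice. This map is surjective, and its kernel has the constant dimension $\val\det(\ad\gamma\mid\mathfrak n_i(F))$.

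It follows that $\cH_j(X_{\ge n}\setminus X_{\ge n+1})=0$. So $\cH_j(X_{\ge n+1})\to\cH_j(X_{\ge n})$ is surjective for all $n$, and $\cH_j(X_{\ge0})\to\cH_j(X)$ is surjective.

Now take the hypercover $\widetilde Y_\bullet\to X$ and the complex $W$ from the proof of Lemma \ref{duality}; here the boundary is empty. The components of the $\widetilde Y_p$ whose images meet $X_{\ge0}$ form a simplicial subscheme, and they span a subcomplex $W^+\subset W$. In each $\Lambda$-orbit of components they form a translate of $\Lambda_+$, because $w_\mu$ is bounded on a projective variety. So each $W^+_p$ is finitely generated over $R_+$.

This simplicial subscheme contains the pullback of the hypercover to $X_{\ge0}$. Therefore $\cH_j(X_{\ge0})\to\cH_j(X)$ factors through $H_j(W^+)$. Thus $\cH_j(X)$ is a quotient of the finitely generated $R_+$-module $H_j(W^+)$, as claimed.
\end{proof}

Suppose that the homology of $X$ is not pure, and put $j=\delta_*(X)\ge1$. By Lemma \ref{finite}, $\cH_j(X)$ is a nonzero $R$-module of finite length. Hence $\Ext^\rho_R(\cH_j(X),R)\ne0$.

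This is the term $E_2^{\rho,j}$ of \eqref{ss}. All terms $E_2^{p,j'}$ with $p>\rho$ or $j'>j$ vanish, so it survives. We conclude that $\cH_c^{\rho+j}(X)\neq0$, which contradicts Theorem \ref{compact}. This proves Theorem \ref{main}.\qed

\section{Remarks on other groups and on related work}\label{sec:remarks}

\subsection{Other groups}

Theorem \ref{main} concerns rational homology over $\C$, and it does not provide pavings. We make no claim about groups with other simple factors. The list \eqref{list} enters through Lemma \ref{key}, the table \eqref{table} and Theorem \ref{minimal}. For a long root vector $e$, the number $d(e)$ grows quadratically with the rank, whereas the argument needs a bound of $\ell+1$. We also note that a related prediction, the conjecture of Oblomkov--Rasmussen--Shende, has been disproved by Su \cite{Su} using a plane branch of multiplicity $32$.

\subsection{Related techniques}

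Solving the equations of an affine Springer fiber degree by degree, as in Lemma \ref{thin}, is the method of \cite{GKM2}. Moving the grading in the direction of an $\fsl_2$-triple comes from $p$-adic harmonic analysis; see Barbasch--Moy \cite{BM} and DeBacker \cite{DB}. Lemma \ref{levi} is a geometric form of the descent to twisted Levi subgroups used by Kim--Murnaghan \cite{KM}.

The complex $W$ is a $\Lambda$-equivariant version of the weight complex of Gillet--Soul\'e \cite{GS}. Finite generation over half-spaces, as in Lemma \ref{finite}, was studied by Bieri--Strebel \cite{BS}. A different induction over Levi subgroups appears in \cite{Ch2}, where the purity conjecture is reduced to the purity of a fundamental domain.

\end{document}
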